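\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ul}{\underline}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} {\it #2}\par\smallskip}

\begin{document}

\title[Smith inequalities for Lagrangian correspondences]{Smith inequalities for cyclic Lagrangian correspondences and covers of three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime. We show that repeating a monotone cyclic Lagrangian correspondence $p$ times cannot decrease the dimension of its quilted Floer cohomology in characteristic $p$. This gives Smith inequalities for cyclic covers in Floer field theory and in instanton homology. The proof rests on a localization principle, by which equivariant Floer cohomology sees, up to a bounded error, only the germ of a Lagrangian along the fixed set. The same principle proves the Smith inequality for sutured Floer homology under every regular cover of odd prime power degree, and for knot Floer homology under cyclic branched covers of every prime power degree.
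\end{abstract}

\maketitle

\section{Introduction}

Let $\ul L=(L_{01},\ldots,L_{r(r+1)})$ be a cyclic generalized Lagrangian correspondence. Thus each $L_{j(j+1)}$ is a Lagrangian submanifold of $M_j^-\times M_{j+1}$, and the symplectic manifolds close up with $M_{r+1}=M_0$. Wehrheim and Woodward defined its quilted Floer cohomology $HF(\ul L)$ in \cite{WW1}, and showed in \cite{WW2} that regular perturbation data may be chosen on each $M_j$ separately. One of their main aims was Floer field theory \cite{WW3}, where a three-manifold with a map to the circle determines a cyclic correspondence between moduli spaces of flat connections. The $p$-fold cyclic cover of the three-manifold then determines the correspondence $\ul L^{(p)}$ that runs $p$ times through $\ul L$.

The group $\Z/p$ rotates $\ul L^{(p)}$, and the fixed generators of the Floer complex are the generators for $\ul L$. For prime $p$ this suggests an analogue of Smith's inequality
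$$
\dim H^*(X;\F_p)\geq \dim H^*(X^{\Z/p};\F_p).
$$
The obstacle is again transversality in a restricted class of perturbations, now the invariant ones. Unlike in the split case, it cannot be removed in general. A regular trajectory for $\ul L$ persists under invariant perturbations, but its $p$-fold repetition need not be regular for $\ul L^{(p)}$. Covering spaces cause the same difficulty in Heegaard Floer theory and in gauge theory.

\subsection*{Results}
In Theorem~\ref{thm:cyclic} we prove, for every prime $p$ and with coefficients of characteristic $p$, that
\begin{equation}\label{eq:one}
\dim HF(\ul L^{(p)})\;\geq\;\dim HF(\ul L).
\end{equation}
Here $\ul L$ is any monotone cyclic correspondence between closed manifolds whose Maslov indices are divisible by some $N\geq3$, and which is relatively spin if $p$ is odd. Corollary~\ref{cor:fft} deduces Smith inequalities for the invariants of \cite{WW3} in all ranks, and for instanton homology.

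In Theorem~\ref{thm:sutured} we prove that
\begin{equation}\label{eq:two}
\dim SFH(\wt Y,\wt\gamma;\F_p)\;\geq\;\dim SFH(Y,\gamma;\F_p)
\end{equation}
for every regular cover of odd prime degree $p$ of a balanced sutured manifold. The proof also covers double covers that come from an integral cohomology class. As a consequence, if $\wt K$ is the lift of a knot $K\subset S^3$ to its cyclic branched cover $\Sigma_q(K)$ of degree $q=p^a$, then
\begin{equation}\label{eq:three}
\dim\widehat{HFK}(\Sigma_q(K),\wt K;\F_p)\;\geq\;\dim\widehat{HFK}(S^3,K;\F_p).
\end{equation}
The double branched cover is a theorem of Hendricks \cite{He}. We know of no earlier proof of \eqref{eq:one} for monotone correspondences, or of \eqref{eq:two} and \eqref{eq:three} for odd $p$.

\subsection*{Idea of Proof}
We never compare Floer trajectories with trajectories in the fixed set. Instead we compare two invariant Lagrangians $L,L'$ that coincide near the fixed set. Theorem~\ref{thm:germ} says that they have the same equivariant Floer cohomology with any third Lagrangian, up to a bounded error. It is used as follows.

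\begin{enumerate}
\item[(a)] For $p$ disjoint copies of a Floer problem, invariant regular data do exist. The complex is a $p$-th tensor power, and its equivariant cohomology grows at a rate equal to the dimension of the original Floer cohomology.
\item[(b)] We realize the $p$-fold cover in the same symplectic manifold as the $p$ disjoint copies, by changing only the Lagrangians. For correspondences, a diagonal is replaced by the graph of a cyclic permutation. For Heegaard diagrams, the curves are moved across branch points. In both cases the germs along the fixed set do not change, up to isotopy.
\item[(c)] The growth rate of equivariant Floer cohomology is at most the dimension of ordinary Floer cohomology.
\end{enumerate}

To prove Theorem~\ref{thm:germ} we construct morphisms $L\to L'\to L$ whose product is, to lowest order in energy, a nonzero polynomial in the equivariant parameter. The lowest order depends only on germs. So it can be computed with $L'$ replaced by a small Hamiltonian perturbation of $L$, where inverse isomorphisms exist for trivial reasons.

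\subsection*{Alternative approaches}
Seidel and Smith \cite{SS} proved a localization theorem for involutions of exact manifolds whose normal data are stably trivial, and \cite{He} is an application of it. Large \cite{La} treated involutions whose normal data are stably isomorphic to the tangent data. This includes the exact analogue of \eqref{eq:one} for $p=2$, and gives inequalities for double covers of three-manifolds. Lipshitz and Treumann \cite{LT} approached double covers through Hochschild homology. Lidman and Manolescu \cite{LM} proved a Smith inequality for all primes for covers between rational homology spheres, using Seiberg--Witten Floer spectra.

For graphs of exact symplectomorphisms, \eqref{eq:one} is due to Seidel \cite{Se3} for $p=2$ and to Shelukhin and Zhao \cite{SZ} in general. Shelukhin \cite{Sh} proved a quantitative version for Hamiltonian diffeomorphisms of monotone manifolds. We owe to these papers both the comparison with a tensor power and the idea of inverting a map by composing it with one in the opposite direction. Our finite-dimensional model for equivariant Floer cohomology is of the kind used by Cazassus \cite{Ca}. A sheaf-theoretic counterpart of Theorem~\ref{thm:germ} is Treumann's Smith theory \cite{Tr}.

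We do not treat minimal Maslov number two. Also, for a closed manifold with a ball removed, \eqref{eq:two} loses a factor $2^{p-1}$, so it does not recover the theorem of \cite{LM}.

\section{Floer cohomology of invariant Lagrangians}\label{sec:floer}

\begin{convention}
Throughout, $p$ is a prime, $G=\Z/p$ and $\F=\F_p$. Let $\Lambda$ be the Novikov field over $\F$ with real exponents of $T$. Its valuation ring $\Lambda_0$ has residue field $\F$. Let $G$ act symplectically on $(X,\omega)$. Lagrangians are closed and connected, and we work in one of two settings.
\begin{enumerate}
\item[(M)] $X$ is closed. There are $\tau>0$ and an integer $N\geq3$ such that the Maslov index of each Lagrangian satisfies $\omega=\tau\mu_L$ and $\mu_L\in N\Z$ on $\pi_2(X,L)$.
\item[(E)] $X$ is a complex manifold with a holomorphic action, and $\omega=-dd^c\Phi$ for an invariant exhausting strictly plurisubharmonic function $\Phi$. Lagrangians are exact for $-d^c\Phi$.
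\end{enumerate}
If $p$ is odd, we fix an oriented equivariant vector bundle $V\to X$. Each Lagrangian then carries an orientation and a spin structure on $TL\oplus V|_L$, which we call its spin structure. An \emph{invariant} Lagrangian is preserved by $G$ together with the isomorphism class of its spin structure. Since $G$ has odd order, the action then lifts uniquely to the spin structure.
\end{convention}

In both settings bubbling is excluded from moduli spaces of dimension at most one. So Floer cohomology $HF(K,L)$ is defined over $\Lambda$, is invariant under Hamiltonian isotopies, has associative unital products, and satisfies $\dim HF(K,L)=\dim HF(L,K)$; see \cite{Oh,Se2,FOOO}. For exact or monotone pairs its dimension equals that of Floer cohomology over $\F$.

Almost complex structures are tame, and standard near infinity in noncompact factors. We call a Floer datum \emph{regular} if its chords are nondegenerate and its strips of index at most one are cut out transversally. Such a datum computes $HF$.

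\begin{definition}
For $n\geq1$ let $G$ act by scalars on $S=S^{2n+1}\subset\C^{n+1}$, and let $B=S/G$. For invariant Lagrangians $K,L$ put
$$
X_n=(X\times T^*S)/G,\qquad L_n=(L\times S)/G,\qquad d_n(K,L)=\dim_\Lambda HF(K_n,L_n).
$$
We write $O(1)$ for a quantity that is bounded independently of $n$.
\end{definition}

The action on $X\times T^*S$ is free, and discs and spheres lift to this cover. Hence ordinary Floer theory applies in $X_n$. The numbers $d_n(K,L)=d_n(L,K)$ are invariant under equivariant Hamiltonian isotopies of $K$ and $L$. The space $H^*(B;\F)$ is free of rank two over $\F[u]/(u^{n+1})$, where $u$ has degree two. We also write $u$ for the pullback of this class to $L_n$.

An equivariant Hamiltonian isotopy makes $K$ transverse to $L$. First make $K\cap X^G$ and $L\cap X^G$ transverse in $X^G$. Then rotate $K$ slightly in the normal directions at these intersection points, using an invariant complex structure. Finally perturb on the free part. After this, $K_n\cap L_n$ is clean. It has a copy of $B$ for each fixed point of $K\cap L$, and a copy of $S$ for each free orbit.

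\begin{proposition}\label{prop:borel}
Let $K,L$ be invariant Lagrangians.
\begin{enumerate}
\item[(a)] We have $d_n(K,L)\leq(2n+2)\dim HF(K,L)$.
\item[(b)] Suppose that some invariant Floer datum for $(K,L)$ is regular and has Floer complex $C_0\otimes C_1^{\otimes p}$. Suppose that $G$ acts trivially on $C_0$, and by cyclic permutation with Koszul signs on $C_1^{\otimes p}$. Then
$$
d_n(K,L)=(2n+2)\dim H(C_0)\dim H(C_1)+O(1).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a Morse function $h$ on $B$ with $2n+2$ critical points. Replace the factor $S$ in $L_n$ by the graph of the pullback of $dh$. Fix a generic family $J^S_t$ on $T^*S$ pulled back from $T^*B$.

For (a), make $K$ and $L$ transverse. Use equivariant structures $J^X_{t,\xi}\oplus J^S_t$, where the first summand depends on the point $\xi\in T^*S$. We claim that these are regular for generic $J^X$. The linearized operator at a strip $(v,w)$ in $X\times T^*S$ is triangular, and its $w$-block is onto. If $v$ is not constant, the regular points of the strip in $X_n$ are dense \cite{FHS}, so some have $\partial_sv\neq0$. Varying $J^X$ there makes the $v$-block onto in the universal problem. If $v$ is constant, the $v$-block is $\partial_s+J(s,t)\partial_t$ on a fixed vector space, with transverse Lagrangian boundary conditions. It has index zero and is injective by Stokes' theorem. The claim follows by the Sard--Smale theorem.

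The projection $X_n\to T^*B$ is holomorphic, so the values of $h$ filter the Floer complex. Strips that preserve the filtration level lie in the fibres over critical points. Each critical point therefore contributes one copy of $HF(K,L)$ to the first page of the spectral sequence. This proves (a).

For (b), the product of the given datum with $J^S_t$ is invariant and regular. Hence
$$
CF(K_n,L_n)=\bigl(C_0\otimes C_1^{\otimes p}\otimes W\bigr)_G,
$$
where $W$ is the Floer complex in $T^*S$. It is free over $\Lambda[G]$ and filtered by $h$, with $\dim H(W)=2$ and $\dim H(W_G)=2n+2$. If $D$ is an acyclic $G$-complex, the filtration shows that $(D\otimes W)_G$ is acyclic. Split $C_1$ as the sum of $H(C_1)$ and an acyclic complex. We may then replace $C_1^{\otimes p}$ by $H(C_1)^{\otimes p}$. This is a sum of $\dim H(C_1)$ trivial representations and a fixed number of free ones. Each trivial summand contributes $(2n+2)\dim H(C_0)$, and each free summand contributes $2\dim H(C_0)$.
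\end{proof}

We also need the low energy part of Floer theory. Let $P_0,P_1,P_2$ be Lagrangians in $X_n$, or exact Lagrangians in a cotangent bundle. Assume that any two intersect cleanly; they may be equal. Choose generic perturbation data as in \cite{Se2}, with small Hamiltonian terms and with almost complex structures close to a fixed one.

Each generator is then a short chord near a component of some $P_i\cap P_j$. Pushing the ends of a strip or triangle $v$ into these components gives a topological polygon. Let $a(v)$ be its area. It is additive under gluing, and it differs from the energy of $v$ by an amount that tends to zero with the Hamiltonian terms.

\begin{lemma}\label{lem:gap}
Fix small neighbourhoods of the components of the intersections $P_i\cap P_j$. There is $\delta>0$ such that, for sufficiently small perturbations, every strip or triangle $v$ satisfies either $a(v)\geq\delta$ or $a(v)=0$. In the second case $v$ is \emph{local}. This means that a strip lies in one of the neighbourhoods. For a triangle it means that each end lies in one of them, and the rest lies in all three.
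\end{lemma}

\begin{proof}
If the energy and the Hamiltonian terms are small, the mean value inequality makes the derivative of $v$ uniformly small. Every segment across an end is then a short path between two of the Lagrangians, so it lies near their intersection. By connectedness the whole end stays near one component. The rest of a triangle has small diameter, so it lies near a point of $P_0\cap P_1\cap P_2$.

Near a clean component the two Lagrangians are modelled on a zero section and a conormal bundle \cite{Po}. We can therefore retract the ends into the intersections and shrink the rest to that point. This shows $a(v)=0$. For all other $v$ the energy is bounded below.
\end{proof}

Weighting $v$ by $T^{a(v)}$ defines the Floer complexes and their products over $\Lambda_0$. Tensoring with $\Lambda$ recovers $HF$. Tensoring with $\F$ keeps only the local curves, and we write
$$
H(P_0,P_1)=\bigoplus_{C\subset P_0\cap P_1}H(P_0,P_1;C)
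$$
for the resulting cohomology, split over the components $C$. We use the following standard description; see \cite{Po}, \cite[\S3]{Se1}, and \cite{Sc} for signs.
\begin{enumerate}
\item[(L1)] $H(P_0,P_1;C)\cong H^*(C;o)$ for a rank one local system $o$ over $\F$ with holonomy $\pm1$.
\item[(L2)] $H(P_1,P_1)$ is the ring $H^*(P_1;\F)$. It acts on $H(P_0,P_1;C)$ by restriction to $C$ and cup product.
\end{enumerate}

\begin{lemma}\label{lem:alg}
Let $C$ be a finitely generated free complex over $\Lambda_0$.
\begin{enumerate}
\item[(a)] The classes in $H(C\otimes\F)$ that lift to cocycles of $C$ form a subspace of dimension at least $\dim H(C\otimes\Lambda)$.
\item[(b)] The kernel of a chain map $C\to C$ on $H(C\otimes\Lambda)$ has dimension at most that of its kernel on $H(C\otimes\F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Lambda_0$ is a valuation ring, $C$ is a direct sum of copies of $\Lambda_0$ with zero differential and of complexes $T^\lambda:\Lambda_0\to\Lambda_0$ with $\lambda\geq0$. This gives (a). It also gives $\dim H(C\otimes\Lambda)\leq\dim H(C\otimes\F)$, and (b) is this inequality for the mapping cone.
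\end{proof}

\section{Lagrangians that agree near the fixed set}

\begin{definition}
Two invariant Lagrangians \emph{agree near the fixed set} if they coincide in a neighbourhood of $X^G$, with isomorphic spin structures there when $p$ is odd.
\end{definition}

\begin{theorem}\label{thm:germ}
Let $K,L,L'$ be invariant Lagrangians. Suppose that $L$ and $L'$ agree near the fixed set, and that $F=L\cap X^G$ is nonempty and connected. In the setting {\rm(M)} suppose also that
\begin{equation}\label{eq:hyp}
d_n(L,L')\geq(2n+2)\dim H^*(F;\F)-O(1).
\end{equation}
Then $d_n(K,L)=d_n(K,L')+O(1)$.
\end{theorem}

\begin{proof}
By symmetry it suffices to prove $d_n(K,L)\leq d_n(K,L')+O(1)$. Products are written in the order of composition.

\step{0}{We put the Lagrangians in position, independently of $n$.}

Make $K$ transverse to $L$. Choose an invariant function $f\geq0$ on $L$ with $f^{-1}(0)=F$, which is Morse--Bott along $F$ and Morse elsewhere. Such a function is obtained by extending the squared distance to $F$ and perturbing on the free part. Scale $f$ so that the graph $L''$ of $\pm df$ lies in an invariant Weinstein neighbourhood of $L$. The sign is fixed in Step 1.

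An equivariant Hamiltonian isotopy fixing $F$ carries $L$ to $L''$. Apply it to $L'$, so that $L'$ now coincides with $L''$ near $F$. Then perturb $L'$ on the free part so that it meets $L$ transversally outside $F$. Both $L_n\cap L'_n$ and $L_n\cap L''_n$ now consist of the clean component $F_n=F\times B$ and a fixed number of copies of $S$. By (L1), these copies contribute $O(1)$ to the dimension of local cohomology.

Use the same perturbation data for $L'_n$ and for $L''_n$. By Lemma~\ref{lem:gap}, a local strip at $F_n$, or a local triangle with both inputs at $F_n$, meets $L'_n$ only near $F_n$. It also stays in the Weinstein neighbourhood of $L_n$. Consequently the groups
$$
A=H(L_n,L'_n;F_n),\qquad A'=H(L'_n,L_n;F_n)
$$
and their local product $m:A'\otimes A\to H^*(L_n;\F)$ are the same as those of $L_n$ and $L''_n$ in $T^*L_n$.

\step{1}{Write $HF_0$ for Floer cohomology in $T^*L_n$ over $\F$. There are maps
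$$
r:HF_0(L_n,L''_n)\to A,\qquad j:A'\to HF_0(L''_n,L_n),
$$
with kernels and cokernels of dimension $O(1)$, such that $j(y)\cdot x=m(y,r(x))$ for all $x$ and $y$.}

Regard $f$ as a function on $L_n$, and assign to each generator the value of $f$ on its component. Choose the sign in Step 0 so that the differential of $CF(L_n,L''_n)$ does not decrease $f$. Then the differential of $CF(L''_n,L_n)$ does not increase $f$. So the generators at $F_n$ span a quotient complex of the first and a subcomplex of the second. This defines $r$ and $j$. The remaining components have local cohomology of dimension $O(1)$, which bounds the kernels and cokernels.

A triangle $v$ with inputs $x\in CF(L_n,L''_n)$ and $y\in CF(L''_n,L_n)$ has $a(v)=f(y)-f(x)$. If $y$ lies at $F_n$, then $a(v)=-f(x)\leq0$. By Lemma~\ref{lem:gap}, $x$ lies at $F_n$ and $v$ is local. This proves the formula.

\step{2}{Let $Z\subset A$ and $Z'\subset A'$ be the subspaces of classes that lift to cocycles of $CF(L_n,L'_n)$ and $CF(L'_n,L_n)$ over $\Lambda_0$, now in $X_n$. Both have codimension $O(1)$.}

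Both groups $HF_0$ in Step 1 are isomorphic to $H^*(L_n;\F)$. The Morse--Bott function $f$ on $L_n$ has minimum $F_n$, and its other critical manifolds are a fixed number of spheres. Hence $A$ and $A'$ both have dimension
$$
\dim H^*(L_n;\F)+O(1)=(2n+2)\dim H^*(F;\F)+O(1).
$$
In the setting (E), filter $CF(L_n,L'_n)$ by action. Since $F_n$ is connected, $A$ lies in a single level. All other levels together have cohomology of dimension $O(1)$. So \eqref{eq:hyp} holds in this setting too.

In either setting, $d_n(L,L')=d_n(L',L)$ is therefore within $O(1)$ of the dimensions of $H(L_n,L'_n)$ and $H(L'_n,L_n)$. Now apply Lemma~\ref{lem:alg}(a).

\step{3}{There are cocycles $e\in CF(L_n,L'_n)$ and $e'\in CF(L'_n,L_n)$ over $\Lambda_0$ whose product reduces to $R(u)\in H^*(L_n;\F)$, for a nonzero polynomial $R$ of degree $O(1)$.}

In $T^*L_n$ the Lagrangians $L_n$ and $L''_n$ are Hamiltonian isotopic. So there are $\alpha\in HF_0(L_n,L''_n)$ and $\beta\in HF_0(L''_n,L_n)$ with $\beta\cdot\alpha=1$. Let $c$, independent of $n$, bound the codimensions of $Z$, of $Z'$ and of the image of $j$.

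Consider the $(2c+1)$-dimensional space of polynomials over $\F$ of degree at most $2c$. The condition $r(\alpha\cdot P(u))\in Z$ cuts out a subspace of codimension at most $c$. The condition $Q(u)\cdot\beta\in j(Z')$ cuts out one of codimension at most $2c$. Choose nonzero solutions $P$ and $Q$, and choose $y\in Z'$ with $j(y)=Q(u)\cdot\beta$. Let $e$ lift $r(\alpha\cdot P(u))$, and let $e'$ lift $y$. By Step 1 the product of $e'$ and $e$ reduces to
$$
m\bigl(y,r(\alpha\cdot P(u))\bigr)=Q(u)\cdot\beta\cdot\alpha\cdot P(u)=Q(u)P(u).
$$
We take $R=QP$.

\step{4}{Multiplication by $w=e'\cdot e$ on $HF(K_n,L_n)$ has kernel of dimension $O(1)$.}

By (L1), $H(K_n,L_n)$ is a sum of a fixed number of copies of $H^*(B;\F)$ and $H^*(S;\F)$. The local systems are trivial, since either $p=2$ or $\pi_1(B)$ has odd order. By (L2), $w$ acts on each copy of $H^*(B;\F)$ as multiplication by $R(u)$. The kernel of this map has dimension at most $2\deg R$. The claim now follows from Lemma~\ref{lem:alg}(b).

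By associativity, multiplication by $w$ factors through $HF(K_n,L'_n)$. Hence $d_n(K,L)-O(1)\leq d_n(K,L')$.
\end{proof}

The hypothesis on germs can be checked on vector bundles. Fix an invariant compatible almost complex structure, and let $\nu\to X^G$ be the normal bundle. If $L$ is invariant, then $F=L\cap X^G$ is Lagrangian in $X^G$. Moreover $TL|_F=TF\oplus\nu_L$ for an invariant Lagrangian subbundle $\nu_L\subset\nu|_F$.

\begin{proposition}\label{prop:match}
Let $L,L'$ be invariant Lagrangians. Let $F_t$ be a Hamiltonian isotopy in $X^G$ from $L\cap X^G$ to $L'\cap X^G$. Let $R_t\subset\nu|_{F_t}$ be a path of invariant totally real subbundles from $\nu_L$ to $\nu_{L'}$. If $p$ is odd, assume that transport along $TF_t\oplus R_t\oplus V$ carries the spin structure of $L$ to that of $L'$. Then an equivariant Hamiltonian isotopy moves $L'$ to a Lagrangian that agrees with $L$ near the fixed set.
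\end{proposition}

\begin{proof}
By polar decomposition we may take the $R_t$ to be Lagrangian. Hamiltonians on $X^G$ extend to invariant Hamiltonians on $X$, so we may assume $F_t=F$ for all $t$.

Lift the path $R_t$ to a path of equivariant symplectic automorphisms of $\nu|_F$. This path is generated by invariant fibrewise quadratic forms. Extend them to compactly supported invariant Hamiltonians that vanish to second order along $X^G$. Their flow fixes $X^G$ and induces the given automorphisms. So we can arrange $TL'=TL$ along $F$, compatibly with the spin structures.

Near $F$, the Lagrangian $L'$ is now the graph of $dg$ over $L$, for an invariant function $g$ vanishing to third order along $F$. The flow of a cut-off of $g$ moves this graph to $L$. It fixes $F$ and has trivial linearization there. Since both Lagrangians meet $X^G$ only in $F$, they now agree near the fixed set.
\end{proof}

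\section{Iterated cyclic Lagrangian correspondences}

Let $\ul L$ be a cyclic correspondence in which all $M_j$ and $L_{j(j+1)}$ are closed and connected. We assume that each $L_{j(j+1)}$ satisfies the conditions in (M), with common constants $\tau$ and $N\geq3$. If $p$ is odd, we assume that $\ul L$ is relatively spin, in the following form. There are oriented vector bundles $V_j\to M_j$ and spin structures on
$$
TL_{j(j+1)}\oplus(TM_j\oplus V_j)\oplus V_{j+1}.
$$
Put $M=M_0\times\cdots\times M_r$ and
$$
\cL=\{(x,y)\in M^-\times M\mid (x_j,y_{j+1})\in L_{j(j+1)}\text{ for all } j \bmod (r+1)\}.
$$
Folding each strip of a quilt along its middle line identifies $HF(\ul L)$ with $HF(\cL,\Delta_M)$. For the diagonal $\Delta_M$ the bundle to be given a spin structure has the form $E\oplus E$ with $E$ oriented, so it has a canonical one.

\begin{theorem}\label{thm:cyclic}
For every such $\ul L$ we have $\dim_\Lambda HF(\ul L^{(p)})\geq\dim_\Lambda HF(\ul L)$.
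\end{theorem}

\begin{proof}
Let $G$ permute the factors of $X=(M^-\times M)^p=(M^p)^-\times M^p$ cyclically. Let $\sigma:M^p\to M^p$ permute the $p$ copies of $M_0$ cyclically and fix all other factors. It commutes with $G$. Consider the invariant Lagrangians
$$
K=\cL^p,\qquad L=\operatorname{graph}(\mathrm{id}),\qquad L'=\operatorname{graph}(\sigma),
$$
with the canonical spin structures on the two graphs. Then $HF(K,L')=HF(\ul L^{(p)})$. The $p$-th power of a regular datum for $(\cL,\Delta_M)$ is invariant and regular. So Proposition~\ref{prop:borel}(b) gives
\begin{equation}\label{eq:power}
d_n(K,L)=(2n+2)\dim HF(\ul L)+O(1).
\end{equation}

\step{1}{After an equivariant Hamiltonian isotopy, $L'$ agrees with $L$ near the fixed set.}

Both graphs meet $X^G=M^-\times M$ in $F=\Delta_M$. Along $F$ their tangent spaces are the graphs of the identity and of $d\sigma$. The latter is the cyclic shift on $TM_0\otimes\R[G]$ and the identity on the other summands.

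If $p$ is odd, rotate each invariant plane of $\R[G]$. This gives a path $\sigma_t$ from the identity to the shift that commutes with $G$ and fixes invariant vectors. Let it act on $TM_0\otimes\R[G]$ and on $V_0\otimes\R[G]$. The graphs of $\sigma_t$ join $\nu_L$ to $\nu_{L'}$. At each time the relevant bundle is identified with the same double $E\oplus E$, so the spin structures correspond.

If $p=2$, the shift is $-1$ on the anti-invariant copy of $TM_0$. There we take $\sigma_t=e^{\pi tJ}$ for a compatible $J$. In both cases Proposition~\ref{prop:match} applies.

\step{2}{Inequality \eqref{eq:hyp} holds.}

We may compute $d_n(L,L')$ before the isotopy of Step 1. The pair $(L,L')$ is a product. One factor is the $p$-th power of the pair $(\Delta_{M'},\Delta_{M'})$, where $M'=M_1\times\cdots\times M_r$. Its complex is $C_1^{\otimes p}$ with $H(C_1)=H^*(M';\Lambda)$.

For the other factor, use the same autonomous Hamiltonian and almost complex structure on all copies of $M_0$, with the signs appropriate to $M_0^-$. Strips unfold to Floer cylinders in $M_0$, on which $G$ acts by rotation. Since $M_0$ is monotone, we can choose a small Morse function and an almost complex structure such that all cylinders of index at most one are regular gradient lines \cite[\S7]{HS}. This invariant datum is regular. Its complex $C_0$ has trivial $G$-action, and is the Morse complex of $M_0$ with coefficients in the local system $o$ of (L1).

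We check that $o$ is trivial for odd $p$. It is the orientation system of a family of Cauchy--Riemann operators on a half-plane. Their boundary conditions are the graphs of $\sigma_t$, along which the spin structure is constant. In the directions tangent to the fixed set the boundary condition is constant, and $M_0$ is oriented. In the normal directions the index is a virtual $G$-bundle without invariant vectors. For odd $p$ a real representation without invariant vectors has a preferred complex structure, namely the one for which the generator has eigenvalues with positive imaginary part. So this index bundle is oriented.

Thus $H(C_0)=H^*(M_0;\Lambda)$. Proposition~\ref{prop:borel}(b) now gives \eqref{eq:hyp}, since $F\cong M_0\times M'$.

\medskip
Combining \eqref{eq:power}, Theorem~\ref{thm:germ} and Proposition~\ref{prop:borel}(a), we obtain
$$
(2n+2)\dim HF(\ul L)-O(1)\leq d_n(K,L')\leq(2n+2)\dim HF(\ul L^{(p)}).
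$$
Divide by $2n+2$ and let $n\to\infty$.
\end{proof}

\begin{corollary}\label{cor:fft}
Let $Y$ be a closed connected oriented three-manifold and $R\subset Y$ a connected oriented nonseparating surface. Let $\wt Y$ be the cyclic cover of degree $p^a$ dual to $R$.
\begin{enumerate}
\item[(a)] Fix a unitary bundle on $Y$ whose rank is coprime to its degree on $R$, and pull it back to $\wt Y$. Over $\F_p$, the invariant of \cite{WW3} for $\wt Y$ has dimension at least that for $Y$.
\item[(b)] If $E\to Y$ is an $SO(3)$-bundle with $w_2(E)[R]\neq0$, and $\wt E$ is its pullback, then instanton homology satisfies
$$
\dim I_*(\wt Y,\wt E;\F_p)\geq\dim I_*(Y,E;\F_p).
$$
\end{enumerate}
\end{corollary}

\begin{proof}
Choose a circle-valued Morse function dual to $R$ with connected fibres of positive genus. By \cite{WW3}, its elementary pieces define a cyclic correspondence $\ul L$ whose Floer cohomology is the invariant in (a). The moduli spaces are monotone, with Chern numbers divisible by two. The correspondences are simply connected and relatively spin, so we can take $N=4$. The moduli spaces have torsion-free cohomology, so the background classes are represented by complex line bundles. The lifted Morse function on $\wt Y$ defines $\ul L^{(p^a)}$. So (a) follows by applying Theorem~\ref{thm:cyclic} $a$ times.

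For (b), order the critical points by index on $Y$, and separately on $\wt Y$. Each manifold is then a union of two compression bodies. By the invariance and composition theorems in \cite{WW3}, the rank two invariant is the Floer cohomology of the two associated Lagrangians. Daemi, Fukaya and Lipyanskiy \cite{DFL} identify the Floer homology of this pair with the quotient of instanton homology by its degree four involution. This quotient has half the dimension.

Sign conventions do not affect the dimension. Indeed, the fundamental group of the path space between the two Lagrangians is trivial or generated by a class of index four. So any two coherent orientations give complexes with isomorphic cohomology after adjoining a fourth root of $-1$.
\end{proof}

\section{Covers of sutured manifolds}

A balanced sutured manifold $(Y,\gamma)$ is described by a diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ with $k$ curves of each kind. Every component of $\Sigma\setminus\boldsymbol\alpha$ and of $\Sigma\setminus\boldsymbol\beta$ meets $\partial\Sigma$. For an admissible diagram, $SFH(Y,\gamma)$ is the Floer homology of the tori $T_\alpha,T_\beta\subset\Sym^k(\Sigma)$ \cite{Ju}.

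For odd $p$ we take $V=0$ and use the signs given by the translation-invariant framings of the tori; compare \cite{AM}. If $H_2(Y;\Z)=0$, all coherent orientations give isomorphic groups. A finite cover of $Y$ is sutured by the preimage of $\gamma$, and is described by the lifted diagram.

\begin{theorem}\label{thm:sutured}
Let $(Y,\gamma)$ be a connected balanced sutured manifold, and let $\wt Y$ be the regular $p$-fold cover determined by a nonzero class $\phi\in H^1(Y;\Z/p)$. If $p=2$, assume that $\phi$ is the reduction of an integral class. Then
$$
\dim SFH(\wt Y,\wt\gamma;\F)\geq\dim SFH(Y,\gamma;\F).
$$
\end{theorem}

\begin{proof}
We may assume $k\geq1$. Identify the interior of $\Sigma$ with a smooth affine curve, still called $\Sigma$.

\step{0}{We place the trivial cover and the given cover inside one branched cover of $\Sigma$.}

Choose disjoint oriented properly embedded lines $c_l\subset\Sigma$, radial near the punctures, and nonzero weights $m_l\in\Z/p$. We require that $\sum m_lc_l$ be dual to $\phi|_\Sigma$, and that the unweighted sums satisfy
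\begin{equation}\label{eq:balance}
\sum_l c_l\cdot\alpha_i=\sum_l c_l\cdot\beta_i=0\qquad\text{for all } i.
\end{equation}
If $p=2$, represent an integral lift of $\phi$ by lines of weight one. Then \eqref{eq:balance} holds because the curves bound discs in $Y$. If $p$ is odd, first represent $\phi|_\Sigma$ by any weighted lines. Then replace each line of weight $m$ by two parallel copies with opposite orientations and weights $2m$ and $m$.

Divide each $c_l$ at a point $z_l$ into rays $c_l^-$ and $c_l^+$, and put $c^\pm=\bigcup_l c_l^\pm$. Let $\pi:\wt\Sigma\to\Sigma$ be the $G$-cover branched at the $z_l$ whose monodromy is the intersection number with $\sum m_lc_l^-$. It is trivial over $\Sigma\setminus c^-$. Over $\Sigma\setminus c^+$ it is the cover determined by $\phi$.

The identity of $\Sigma$ is isotopic through embeddings to a diffeomorphism onto $\Sigma\setminus c^-$, and to one onto $\Sigma\setminus c^+$. This gives two copies of the diagram,
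$$
(\Sigma\setminus c^-,\boldsymbol\alpha^0,\boldsymbol\beta^0)\qquad\text{and}\qquad(\Sigma\setminus c^+,\boldsymbol\alpha^1,\boldsymbol\beta^1).
$$
The first lifts to $p$ disjoint copies of itself, and the second to a diagram for $\wt Y$. Let $X=\Sym^{pk}(\wt\Sigma)$. For $\epsilon=0,1$ the lifted curves define invariant tori $\wt T_\alpha^\epsilon,\wt T_\beta^\epsilon\subset X$. These meet $X^G$ only in the component
$$
Z=\{\pi^*D\mid D\in\Sym^k(\Sigma)\}\cong\Sym^k(\Sigma),
$$
and they meet it in the tori $T_\alpha^\epsilon,T_\beta^\epsilon$ of the curves downstairs.

\step{1}{After isotopies of the curves within $\Sigma\setminus c^-$ and $\Sigma\setminus c^+$ respectively, $X$ has a structure of type {\rm(E)} for which the four tori are exact Lagrangians.}

Let $\psi$ be the $G$-average of the squared norm for a closed algebraic embedding of $\wt\Sigma$ in affine space. The form $-d^c\psi$ descends to $\Sigma\setminus\{z_l\}$. Every sector at a puncture has infinite area.

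On either side of a curve $\alpha_i^\epsilon$, the complement of $\boldsymbol\alpha^\epsilon$ and the relevant rays contains such a sector. A finger move into it changes $\int_{\alpha_i^\epsilon}d^c\psi$ by any desired amount of the corresponding sign. So we can make all the curves exact, with $\boldsymbol\alpha^\epsilon$ transverse to $\boldsymbol\beta^\epsilon$. Periodic domains then have area zero. Hence both diagrams and their lifts are admissible.

The function $D\mapsto\sum_{x\in D}\psi(x)$ on $X$ is continuous, exhausting and strictly plurisubharmonic, and it is smooth off the diagonal. By Richberg's theorem \cite{Ri} it can be smoothed without changing it near the four tori; compare \cite{Pe,He}. Averaging over $G$ gives $\Phi$.

\step{2}{We have $\dim HF(\wt T_\alpha^1,\wt T_\beta^1)=\dim SFH(\wt Y,\wt\gamma;\F)$ and}
\begin{equation}\label{eq:sfhpower}
d_n(\wt T_\alpha^0,\wt T_\beta^0)=(2n+2)\dim SFH(Y,\gamma;\F)+O(1).
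\end{equation}

Let $\Omega\subset\Sigma\setminus c^-$ be the union of $\boldsymbol\alpha^0\cup\boldsymbol\beta^0$ with the bounded components of its complement. A point $w\in\wt\Sigma\setminus\pi^{-1}(\Omega)$ can be moved to infinity without crossing a lifted curve. So every strip has intersection number zero with the hypersurface of divisors that contain $w$. By positivity of intersections, holomorphic strips stay in the compact subset $\Sym^k(\Omega)^p$ of the open set $\Sym^k(\Sigma\setminus c^-)^p\subset X$. Their energy is bounded. By Gromov compactness, strips for all nearby almost complex structures stay in a prescribed neighbourhood of that subset.

Choose a regular path $J$ for the diagram downstairs, close to the integrable structure and equal to it outside a small neighbourhood of $\Sym^k(\Omega)$. Its strips are confined by the same positivity argument. Extend the $p$-th power of $J$ from a neighbourhood of $\Sym^k(\Omega)^p$ to an invariant path on $X$, close to the integrable structure. The strips in $X$ are then exactly the $p$-tuples of strips downstairs. So Proposition~\ref{prop:borel}(b) gives \eqref{eq:sfhpower}.

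For the second diagram, the same argument confines the strips to $\Sym^{pk}(\pi^{-1}(\Sigma\setminus c^+))$. There they define $SFH(\wt Y,\wt\gamma)$.

\medskip
Now let $\boldsymbol\alpha^t$ be an isotopy in $\Sigma$ from $\boldsymbol\alpha^0$ to $\boldsymbol\alpha^1$, with tori $T_\alpha^t\subset Z$. Since $\boldsymbol\alpha^0$ misses $c^-$ and $\boldsymbol\alpha^1$ misses $c^+$, the signed number of times that $\alpha_i^t$ crosses $z_l$ is $c_l\cdot\alpha_i$, up to an overall sign. Steps 3 and 4 apply equally to $\boldsymbol\beta$.

\step{3}{The path $T_\alpha^t$ is homotopic, relative to its ends, to a Hamiltonian isotopy in $(Z,\omega|_Z)$.}

Let $\chi$ be a smooth strictly subharmonic function on $\Sigma$. The classes $[\alpha_i]\in H_1(\Sigma;\R)$ are independent, and every class in $H^1(\Sigma;\C)$ has a holomorphic representative. So there is a smooth family of harmonic functions $h_t$ with $\int_{\alpha_i^t}d^c(\chi+h_t)=0$ for all $i$.

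Smooth the function $\sum\chi(x_i)$ on $Z$ as in Step 1, without changing it near the compact set $\bigcup_tT_\alpha^t$. Then add the pluriharmonic function $\sum h_t(x_i)$. The result is a family of strictly plurisubharmonic functions $\Theta_t$ such that $T_\alpha^t$ is an exact Lagrangian for $-d^c\Theta_t$.

Choose $b$ with $\Phi<b$ on all $T^t_\alpha$, and put $\Theta_*=C(\Phi|_Z-b-1)$ for a large constant $C$. On $\{\Phi\leq b+2\}$ replace $\Theta_t$ by the regularized maximum of $\Theta_t$ and $\Theta_*$, and extend it by $\Theta_*$. This does not change $\Theta_t$ near the tori, and now $\Theta_t=\Theta_*$ outside a fixed compact set.

The tori $T_\alpha^0$ and $T_\alpha^1$ are also exact Lagrangians for $\Theta_*$. So we can extend the path $(\Theta_t,T_\alpha^t)$ at both ends by straight segments of potentials leading to $\Theta_*$, keeping the tori constant. For each potential $\Theta$ on the extended path, apply Moser's argument along the segment from $\Theta_*$ to $\Theta$. It gives a compactly supported isotopy whose end map pulls $d^c\Theta$ back to $d^c\Theta_*$ plus an exact form. These isotopies depend continuously on $\Theta$, and are trivial for $\Theta=\Theta_*$. Pulling back the tori gives a homotopic path of exact Lagrangians for $\Theta_*$. Such a path is a Hamiltonian isotopy.

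\step{4}{The normal bundles of $\wt T_\alpha^0$ and $\wt T_\alpha^1$ are joined by invariant totally real subbundles over $T_\alpha^t$. If $p$ is odd, the transported spin structure differs from the standard one by the restriction of a class in $H^1(X;\Z/2)$, and this class is the same for $\boldsymbol\alpha$ and $\boldsymbol\beta$.}

The tori $T_\alpha^t$ avoid the diagonal of $Z$. Over them, $\nu$ is the sum of $k$ pullbacks of the normal bundle of $\Sigma$ in $\Sym^p(\wt\Sigma)$. We can therefore work with one curve $\alpha_i^t$ at a time.

That normal bundle is a sum of line bundles $\nu_1\oplus\cdots\oplus\nu_{p-1}$, one for each nontrivial character of $G$. At an unbranched point $x$, a choice of lift $\tilde x$ gives isomorphisms $\iota_j:\nu_j\to T_x\Sigma$, which record the displacement of $\tilde x$. Changing the lift multiplies $\iota_j$ and $\iota_{p-j}$ by inverse $p$-th roots of unity. Hence the maps
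$$
\iota_j\otimes\iota_{p-j}:\nu_j\otimes\nu_{p-j}\to T\Sigma^{\otimes2},\qquad
\iota_j^{\otimes p}:\nu_j^{\otimes p}\to T\Sigma^{\otimes p}
$$
are well defined away from the branch points.

Near $z_l$, choose coordinates in which $\pi$ is $w=y^p$. Divisors of degree $p$ are the zero sets of polynomials $y^p+a_1y^{p-1}+\cdots+a_{p-1}y-w$. The vectors $\partial/\partial a_s$ span the eigenlines, and the indices $s$ and $p-s$ give conjugate characters. Differentiating the equation shows that $\partial/\partial a_s$ displaces the image $y^p$ of a root $y$ by $-y^{p-s}$. Since $y^{p-s}y^s=w$, the map $\iota_j\otimes\iota_{p-j}$ has a simple zero at every $z_l$, whatever the weight $m_l$. The map $\iota_j^{\otimes p}$ has a zero of some order $n_{jl}$.

Let $\tau$ be the tangent field of $\alpha_i^t$. For $t=0,1$ fix a lift of the curve, and put $s_j=\iota_j^{-1}\tau$. If $p$ is odd, the normal bundle of the lifted torus is the sum of the planes
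$$
\{\zeta s_j+\bar\zeta s_{p-j}\mid\zeta\in\C\},\qquad 1\leq j<p/2.
$$
If $p=2$, it is the line $\R s_1$. Any nonzero vectors $s_j,s_{p-j}$ define an invariant totally real subspace in this way. For odd $p$ it is unchanged when the pair is replaced by $(cs_j,\bar cs_{p-j})$ with $c\in\C^*$.

So in both cases the subbundles extend over the cylinder swept out by $\alpha_i^t$ provided that each $\nu_j\otimes\nu_{p-j}$ has relative Chern number zero with respect to $s_j\otimes s_{p-j}$. The section $\tau\otimes\tau$ is nowhere zero on the cylinder. Hence this Chern number is $\pm\sum_lc_l\cdot\alpha_i$, which vanishes by \eqref{eq:balance}.

Let $p$ be odd. The $j$-th plane bundle over the cylinder is isomorphic to $\nu_j$, and its standard framings at the two ends are given by $s_j$. Its relative Euler number $e_j$ satisfies $pe_j=\pm\sum_ln_{jl}\,c_l\cdot\alpha_i$. The tangential directions are framed throughout by $\tau$. As $p$ is odd, the transported and the standard spin structure therefore differ along $\alpha_i^1$ by
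$$
\sum_{j<p/2}e_j\equiv\eta(\alpha_i)\pmod2,\qquad
\eta=\sum_l\sum_{j<p/2}n_{jl}\,\mathrm{PD}[c_l]\in H^1(\Sigma;\Z/2).
$$
The pullback $\pi^*\eta$ defines an invariant class $\wt\eta\in H^1(X;\Z/2)$. Its value on the $i$-th circle of $T_\alpha^1\subset Z$ is $p\,\eta(\alpha_i)\equiv\eta(\alpha_i)$. This is the required class, and it does not depend on the curves.

\step{5}{We conclude by two applications of Theorem~\ref{thm:germ}.}

If $p$ is odd, twist the spin structures of both $\wt T_\alpha^1$ and $\wt T_\beta^1$ by $\wt\eta$. This does not change their Floer cohomology, since the twist comes from a single local system on $X$.

By Steps 3 and 4 and homotopy lifting, Proposition~\ref{prop:match} applies to the pair $(\wt T_\alpha^0,\wt T_\alpha^1)$ and to the pair $(\wt T_\beta^0,\wt T_\beta^1)$. The fixed loci are connected tori. Hence Theorem~\ref{thm:germ} gives
$$
d_n(\wt T_\alpha^0,\wt T_\beta^0)=d_n(\wt T_\alpha^1,\wt T_\beta^0)+O(1)=d_n(\wt T_\alpha^1,\wt T_\beta^1)+O(1).
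$$
By Step 2 and Proposition~\ref{prop:borel}(a), it follows that
$$
(2n+2)\dim SFH(Y,\gamma;\F)-O(1)\leq(2n+2)\dim SFH(\wt Y,\wt\gamma;\F).
$$
Divide by $2n+2$ and let $n\to\infty$.
\end{proof}

\begin{corollary}
For odd $p$, inequality \eqref{eq:two} holds for every regular cover whose degree is a power of $p$. Inequality \eqref{eq:three} holds for every knot $K\subset S^3$ and every prime power $q=p^a$.
\end{corollary}

\begin{proof}
A regular cover with a $p$-group of deck transformations is a tower of regular $p$-fold covers. This proves the first statement.

The group $\widehat{HFK}$ is the sutured Floer homology of the knot complement with two meridional sutures \cite{Ju}. The $q$-fold cyclic cover of this sutured manifold is the complement of $\wt K$, again with two meridional sutures. It is a tower of $p$-fold covers, each determined by an integral class, so Theorem~\ref{thm:sutured} applies at every stage. Since $\Sigma_q(K)$ is a rational homology sphere, both complements have $H_2=0$, and the groups do not depend on the choice of signs.
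\end{proof}

\end{document}
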